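# Walk Intersections and Gaussian Limits of the Long-Range XY Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The XY model on $\mathbb Z^d$, $d\le3$, with couplings $|x-y|^{-3d/2}$ sits exactly at its upper critical dimension. We prove that at the critical point, every scaling limit of its canonically normalized spin field is Gaussian. The same holds for any other normalization, provided the limiting covariance decays at infinity. For $d=1$ we obtain a logarithmic rate that is uniform as the critical point is approached.

*MSC:* 82B20, 82B27, 60K35. *Key words:* XY model, triviality, random walk representation.

## 1. Introduction

Aizenman (1982) and Fröhlich (1982) showed that critical ferromagnets have Gaussian scaling limits above dimension four. Fröhlich's argument covers spins with one or two components. Both proofs bound the deviation from Wick's rule by the expected number of intersections of two random paths. At the upper critical dimension this expectation is only known to be bounded, and the method fails. Aizenman and Duminil-Copin (2021) overcame this for the Ising and scalar $\varphi^4$ models on $\mathbb Z^4$.

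For couplings $|x|^{-d-\alpha}$ with $0<\alpha<2$, the predicted upper critical dimension is $2\alpha$ (Fisher, Ma and Nickel (1972)). Panis (2023) treated the marginal case $\alpha=d/2$ for the Ising model. His proof, like that of Aizenman and Duminil-Copin, depends on Ising random currents. For spins with a continuous symmetry, the renormalization group results of Bauerschmidt, Brydges and Slade (2014) and Slade (2018) require weak coupling, and Slade lists the case $\alpha=d/2$ as open. Theorem 1.1 below establishes Gaussianity in this case for the XY model. In the plane, this is the dipolar model with couplings $|x|^{-3}$.

**Definition.** Fix $d\in\{1,2,3\}$ and put $\alpha:=d/2$. Let $J_{xy}:=|x-y|^{-3d/2}$ for $x\ne y$, and $J_{xx}:=0$. The **XY model** in a finite set $\Lambda\subset\mathbb Z^d$ is the law of unit complex spins $\sigma_x=e^{i\theta_x}$ with density proportional to
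$$e^H,\qquad H:=\sum_{x,y\in\Lambda}K_{xy}\sigma_x\bar\sigma_y,\qquad K_{xy}:=\beta J_{xy}/2 .$$
Expectations of monomials in the spins increase with $\Lambda$ and $\beta$ (Ginibre (1970)). Their limits define a translation-invariant state $\langle\cdot\rangle$, which is left-continuous in $\beta$. Let
$$G(x):=\langle\sigma_0\bar\sigma_x\rangle,\qquad \chi:=\sum_xG(x),\qquad \beta_c:=\sup\{\beta:\chi<\infty\}.$$

Write $B_L:=[-L,L]^d\cap\mathbb Z^d$ and $V_L:=\sum_{x,y\in B_L}G(x-y)$. For a bounded, compactly supported $f:\mathbb R^d\to\mathbb C$, put
$$\Phi_L(f):=L^{-3d/4}\sum_xf(x/L)\,\sigma_x .$$
This canonical normalization corresponds to the predicted decay $G(x)\asymp|x|^{-\alpha}$ at $\beta_c$. A rotation-invariant complex random variable $\Phi$ is Gaussian if and only if
$$\Gamma_n(\Phi):=n!\,\langle|\Phi|^2\rangle^n-\langle|\Phi|^{2n}\rangle$$
vanishes for all $n$.

**Theorem 1.1.** *Let $\beta=\beta_c$. For all $n$ and $f$, we have $\Gamma_n(\Phi_L(f))\to0$ as $L\to\infty$. Consequently, every subsequential limit in law of $\Phi_L$ is a centered Gaussian field.*

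We deduce this from a bound on the number of non-Gaussian scales. Let $\Delta_n(L):=\Gamma_n\big(\Phi_L(\mathbf 1_{[-1,1]^d})\big)$.

**Lemma 1.2.** *There are constants $p$ and $C_n$ such that for all $\beta\in[\beta_c/2,\beta_c]$ and $\delta\in(0,1)$,*
$$\#\{k\ge0:\Delta_n(2^k)>\delta\}\le C_n\delta^{-p}.$$

In one dimension we can say more. The next theorem also covers massive scaling limits, and it shows that the normalization is the correct one.

**Theorem 1.3.** *Let $d=1$. There is $c>0$ such that for all $\beta\in[\beta_c/2,\beta_c]$ and $L\ge2$,*
$$|\Gamma_n(\Phi_L(f))|\le C_{n,f}(\log L)^{-c}.$$
*Moreover, $V_L\asymp L^{3/2}$ uniformly for $1\le L\le\chi^2$, and for all $L\ge 1$ at $\beta_c$.*

For $d=2,3$ we do not prove a matching lower bound on $V_L$. The following corollary shows that a different normalization cannot produce a non-Gaussian limit whose covariance decays at infinity.

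**Corollary 1.4.** *Let $\beta=\beta_c$, and let $L_j\to\infty$ be integers such that*
$$\lim_{R\to\infty}\ \limsup_{j\to\infty}\ L_j^{2d}\,G(RL_je_1)/V_{L_j}=0. \tag{1.1}$$
*Then $\Gamma_n\big(V_{L_j}^{-1/2}\sum_xf(x/L_j)\sigma_x\big)\to0$ for all $n$ and $f$.*

Section 2 sets up the random walk representation and outlines the argument. Section 3 proves a log-concavity inequality, which guarantees a supply of long jumps. In Section 4 we use these jumps to prove Lemma 1.2 and Theorem 1.1. Theorem 1.3 is proved in Section 5, and Corollary 1.4 in Section 6.

Throughout, $\beta\in[\beta_c/2,\beta_c]$. The positive constants $c,C$ depend only on $d$ unless indicated otherwise.

## 2. Random Walks and Heuristics

We use Ginibre's inequality, which states that $\cos(m\cdot\theta)$ and $\cos(m'\cdot\theta)$ are nonnegatively correlated for any nonnegative couplings and any integer vectors $m,m'$. We also use two standard bounds:
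$$G(x)\le G(y)\quad\text{if } |x|_\infty\ge|y|_1, \tag{2.1}$$
$$G(x)\le Cg(x),\qquad\text{where } g(x):=(1+|x|)^{-\alpha}. \tag{2.2}$$
We recall briefly why they hold for our couplings.

Inequality (2.1) follows from the reflection inequality $G(x-y)\ge G(x-y^*)$ of Messager and Miracle-Solé (1977) and Hegerfeldt (1977). Here $x,y$ lie on the same side of a coordinate or diagonal mirror, and $^*$ denotes reflection. To check it, work in a symmetric box and write the angles at $x,x^*$ as $\phi_x\pm\psi_x$. The bonds $xy$, $x^*y^*$, $xy^*$, $x^*y$ contribute
$$2\beta\cos(\phi_x-\phi_y)\big[(J_{xy}+J_{xy^*})\cos\psi_x\cos\psi_y+(J_{xy}-J_{xy^*})\sin\psi_x\sin\psi_y\big]$$
to $H$, and $J_{xy}\ge J_{xy^*}$. The bond $xx^*$ contributes $\beta J_{xx^*}(2\cos^2\psi_x-1)$. The difference of the two correlations is $2\langle\cos(\phi_x-\phi_y)\sin\psi_x\sin\psi_y\rangle$. After discarding constants and expanding $e^H$, every integral is nonnegative.

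For (2.2), the Simon–Lieb inequality (Simon (1980), Lieb (1980), Rivasseau (1980)) implies that $\chi\to\infty$ as $\beta\uparrow\beta_c$. It also implies that for $\beta<\beta_c$ the susceptibility on large tori is bounded. Since $J$ is reflection positive, the Fourier transform of the torus two-point function is at most $C\beta^{-1}|k|^{-\alpha}$ for $k\ne0$ (Fröhlich, Israel, Lieb and Simon (1978)). Together with Ginibre's inequality, these facts give $0<\beta_c<\infty$ and $V_L\le CL^{3d/2}$. Now (2.1) yields (2.2) for $\beta<\beta_c$, and left-continuity extends it to $\beta_c$.

A **walk** is a sequence $\omega=(\omega_0,\dots,\omega_m)$, $m\ge0$, of sites with $\omega_i\ne\omega_{i-1}$. We use the same symbol for its set of sites. If $\omega$ ends at $u$ and $\omega'$ starts at $v\neq u$, then $\omega\circ\omega'$ is the walk obtained by joining them with the step $(u,v)$. For a finite family $\Omega$ of walks, $j_x(\Omega)$ is the total number of visits to $x$.

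The next lemma is the representation of Brydges, Fröhlich and Spencer (1982); see also Fernández, Fröhlich and Sokal (1992). We prove it in the form that we need.

**Lemma 2.1.** *Let $\beta<\beta_c$. There are weights $z(\Omega)\ge0$, with $z(\varnothing)=1$, that are invariant under translation, reordering and reversal of walks, and satisfy:*

1. $\displaystyle\Big\langle\prod_{i=1}^n\bar\sigma_{x_i}\sigma_{y_i}\Big\rangle=\sum_{\pi\in S_n}\ \sum_{\omega^i:\,x_i\to y_{\pi(i)}}z(\omega^1,\dots,\omega^n)$.
2. $z(\Omega,\omega\circ\omega')=K_{uv}\,z(\Omega,\omega,\omega')$, *where $(u,v)$ is the joining step.*
3. $\sum_{\omega:x\to y}z(\Omega,\omega)\le z(\Omega)\,G(x-y)$.
4. $z(\Omega,\Omega')\ge z(\Omega)z(\Omega')$ *if $\Omega$ and $\Omega'$ share no site.*
5. $\sum_{\omega:x\to y,\ \omega\ni w}z(\omega)\le C\sum_{\omega:x\to w}\sum_{\omega':w\to y}z(\omega,\omega')$.

*Proof.* First work in a finite set $\Lambda$. Let $\nu_0$ be the unit mass at $1$. For $j\ge1$, let $\nu_j(dr):=(1-r)^{j-1}dr/(j-1)!$ on $[0,1]$. Then $\int r^k\,d\nu_j=k!/(k+j)!$ for all $j,k\ge0$.

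For $j\in\mathbb N^\Lambda$, let $\ell_j(F)$ be the integral of $F$ when $\sigma_x=\sqrt{r_x}\,e^{i\theta_x}$, with $r_x$ distributed according to $\nu_{j_x}$ and $\theta_x$ uniform. Checking on monomials gives
$$\ell_j(\bar\sigma_xF)=\ell_{j+\delta_x}(\partial F/\partial\sigma_x). \tag{2.3}$$
Let $K(\Omega)$ be the product of $K$ over all steps of $\Omega$, and put
$$z_\Lambda(\Omega):=K(\Omega)\,\ell_{j(\Omega)}(e^H)/\ell_0(e^H).$$
Property (2) and the invariance under reordering and reversal are immediate. Since $\partial H/\partial\sigma_x=\sum_yK_{xy}\bar\sigma_y$, iterating (2.3) gives (1). The remainder after $m$ steps is $O(C^m/\lfloor m/|\Lambda|\rfloor!)$, which tends to $0$.

Let $Z(r)$ be the partition function with couplings $K_{xy}\sqrt{r_xr_y}$, so that $\ell_j(e^H)=\int Z(r)\prod_xd\nu_{j_x}$. By (2.3), the left side of (3) equals $K(\Omega)\ell_{j(\Omega)}(\bar\sigma_x\sigma_ye^H)/\ell_0(e^H)$. Ginibre's inequality, applied for each fixed $r$, gives (3).

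Ginibre's inequality also shows that $\partial\log Z/\partial\sqrt{r_x}$ is nondecreasing in $r$. Hence $Z(rr')Z(1)\ge Z(r)Z(r')$ whenever $r$ and $r'$ differ from $1$ on disjoint sets. This proves (4). Taking $r'$ to be the indicator of a subset shows that $z_\Lambda(\Omega)$ decreases in $\Lambda$.

For (5), suppose that a walk visits $w$ exactly $j\ge1$ times. It can be cut at $w$ in $j$ ways into two walks that share the cutting vertex, and each cut raises $j_w$ by one. Changing $r_w$ changes $Z(r)$ by at most a bounded factor, and $\nu_j$ has mass $1/j!$. So each cut multiplies the weight by at least $c/(j+1)$. Summing over the $j$ cuts gives (5).

Let $G^+:=\delta_0+K*G$. A visit to $w$ either ends the walk or is followed by a step, so (2) and (3) give
$$\sum_{\omega:x\to y}z(\Omega,\omega)\,j_w(\omega)\le z(\Omega)\,G(x-w)\,G^+(w-y). \tag{2.4}$$
Since $\chi<\infty$, the right side is summable in $w$. Thus walks that are very long or go very far have small total weight, uniformly in $\Lambda$. Therefore all the assertions, including (2.4), pass to $z:=\lim_{\Lambda\uparrow\mathbb Z^d}z_\Lambda$. ∎

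Let $\mathcal W_L$ be the set of walks with both endpoints in $B_L$. Its total weight is $V_L\le CL^{3d/2}$. Define
$$I(L):=L^{-3d}\sum_{\substack{\omega,\omega'\in\mathcal W_L\\ \omega\cap\omega'\ne\varnothing}}z(\omega)z(\omega'),\qquad \rho_L(w):=\sum_{\omega\in\mathcal W_L,\ \omega\ni w}z(\omega).$$
By (2.2), we have $G^+\le Cg$. Also
$$\sum_{x\in B_L}g(x-w)\le CL^d(L+|w|)^{-\alpha}\le CL^\alpha. \tag{2.5}$$
Hence (2.4) gives
$$\rho_L(w)\le CL^{2d}(L+|w|)^{-d},\qquad \sum_w\rho_L(w)^2\le CL^{3d}. \tag{2.6}$$
The sum in (2.6) is the weighted total of $|\omega\cap\omega'|$ over all pairs in $\mathcal W_L$. The first bound also shows that for $\delta\in(0,1)$ we can fix $D=D(\delta):=C_1\delta^{-1/d}\ge1$ so that
$$\sum_{w\notin B_{DL}}\rho_L(w)^2\le\delta L^{3d}/2\qquad\text{for all }L\ge1. \tag{2.7}$$

**Lemma 2.2.** *If $f$ is supported in $[-\lambda,\lambda]^d$ with $\lambda\ge1$, then*
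$$|\Gamma_n(\Phi_L(f))|\le\|f\|_\infty^{2n}\lambda^{3dn/2}\Delta_n(\lambda L).$$
*Moreover, $\Delta_n(L)\le C_nI(L)$ for $\beta<\beta_c$.*

*Proof.* Suppose that $\beta<\beta_c$, and consider
$$\sum_{\pi\in S_n}\prod_iG(x_i-y_{\pi(i)})-\Big\langle\prod_i\bar\sigma_{x_i}\sigma_{y_i}\Big\rangle. \tag{2.8}$$
This is nonnegative by parts (1) and (3) of Lemma 2.1, and it remains so at $\beta_c$ by left-continuity. The first assertion follows.

By part (4), the expression (2.8) is at most the sum of $\prod_iz(\omega^i)$ over the families in which some two walks meet. Summing over endpoints in $B_L$ gives
$$L^{3dn/2}\Delta_n(L)\le n!\binom n2V_L^{\,n-2}L^{3d}I(L). \tag{2.9}$$
Since $V_L\le CL^{3d/2}$, this proves the second assertion. ∎

Here is an informal outline of what follows. By (2.6), two walks at scale $L$ have a bounded number of common sites on average. To prove that they rarely meet, one would like to show that their intersections come in large clusters. For independent Markov chains, arguments of this kind go back to Fitzsimmons and Salisbury (1989) and Lawler (1991). Our walks are not Markovian, and we have no lower bound on how they continue after meeting.

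Instead, we construct clusters. Suppose that walks meet with substantial weight at a scale $s\ll L$. Take two walks at scale $L$ that make long jumps at the same place, and replace those jumps by detours through two intersecting pairs of walks at scale $s$. This produces two intersections a prescribed distance apart. Each such scale $s$ then uses up a fixed part of the first moment (2.6), so there are only boundedly many of them.

## 3. Log-Concavity and Long Jumps

In this section and the next, $\beta<\beta_c$ unless stated otherwise. For fixed $L$, put
$$W(u,v):=\sum_{\omega:u\to B_L}\ \sum_{\omega':v\to B_L}z(\omega,\omega')=\frac12\Big\langle\bar\sigma_u\bar\sigma_v\Big(\sum_{x\in B_L}\sigma_x\Big)^2\Big\rangle .$$
For $u\ne v$, the quantity $K_{uv}W(u,v)$ is the weight with which walks in $\mathcal W_L$ take the step $(u,v)$. By Lemma 2.1(3) and (2.5), $W\le CL^d$. The next lemma bounds $W$ from below by its values on the diagonal, however far apart $u$ and $v$ are.

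**Lemma 3.1.** $W(u,v)^2\ge W(u,u)\,W(v,v)$.

*Proof.* We use Alexandrov's inequality for permanents (Alexandrov (1938); see van Lint (1981)). If $A$ is a nonnegative $m\times(m-2)$ matrix and $a,b$ are nonnegative columns, then
$$\operatorname{per}(A,a,b)^2\ge\operatorname{per}(A,a,a)\operatorname{per}(A,b,b). \tag{3.1}$$

It suffices to work in a finite set $\Lambda\supset B_L\cup\{u,v\}$, with $u\ne v$. For $N\ge1$, let $q:=N(|\Lambda|-1)$ and
$$F_N(\sigma):=\Big(\sum_{x\in B_L}\sigma_x\Big)^2\prod_{x\ne y}\Big(\sigma_y+\frac{K_{xy}}N\sigma_x\Big)^N,$$
where the product is over ordered pairs in $\Lambda$. When all $|\sigma_x|=1$, the functions $F_N\prod_x\sigma_x^{-q}$ converge uniformly to $(\sum_{x\in B_L}\sigma_x)^2e^H$. Let $c_{uv}$ be the coefficient of $\sigma_u\sigma_v\prod_x\sigma_x^q$ in $F_N$. As $N\to\infty$, it converges to $2Z(1)$ times the finite-volume version of $W(u,v)$. The same holds for $c_{uu}$ and $c_{vv}$.

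Now $F_N$ is a product of $m:=q|\Lambda|+2$ linear forms with nonnegative coefficients. Let $a_x$ be the column of coefficients of $\sigma_x$ in these forms. The coefficient of $\prod_x\sigma_x^{k_x}$ in $F_N$ is the permanent of the matrix containing $k_x$ copies of each $a_x$, divided by $\prod_xk_x!$. Apply (3.1) with $A$ containing $q$ copies of every $a_x$, and with $a=a_u$, $b=a_v$. This yields
$$(q+1)^4c_{uv}^2\ge(q+1)^2(q+2)^2c_{uu}c_{vv}.$$
Let $N\to\infty$ and then $\Lambda\uparrow\mathbb Z^d$. ∎

A **cube** of side $R=2^k$ is a set $Ry+\{0,\dots,R-1\}^d$ with $y\in\mathbb Z^d$. For $R\ge4$, its **cells** are the $4^d$ cubes of side $R/4$ that it contains. Call a cube of side $R$ **good** if it has a cell $P$ with
$$\sum_{u,v\in P}W(u,v)\ge c_1\delta^4L^dR^{2d}. \tag{3.2}$$

**Lemma 3.2.** *The constant $c_1>0$ can be chosen so that the following holds. If $I(L)\ge\delta$ with $\delta\in(0,1)$, and $R\in[4,L]$ is a power of $2$, then at least $c\,\delta(L/R)^d$ cubes of side $R$ are good.*

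*Proof.* Put $t(w):=(W(w,w)/L^d)^{1/2}$, so that $t\le C$. By Lemma 2.1(5), $\rho_L\le CL^dt^2$. Since $\sum_w\rho_L(w)^2\ge L^{3d}I(L)$, inequality (2.7) gives
$$\sum_{w\in B_{DL}}t(w)\ge c\sum_{w\in B_{DL}}t(w)^4\ge c\,\delta L^d.$$
At most $C\delta^{-1}(L/R)^d$ cubes $P$ of side $R/4$ meet $B_{DL}$. The averages $t_P$ of $t$ over them sum to at least $c\,\delta(L/R)^d$.

If $c'$ is small enough, the cubes with $t_P<c'\delta^2$ contribute at most half of this lower bound. Since $t_P\le C$, at least $c\,\delta(L/R)^d$ of the cubes $P$ have $t_P\ge c'\delta^2$. For each of these, Lemma 3.1 gives
$$\sum_{u,v\in P}W(u,v)\ge L^d|P|^2t_P^2\ge c\,\delta^4L^dR^{2d}.$$
Each cube of side $R$ has only $4^d$ cells, so the lemma follows. ∎

## 4. Inserting Intersections

Say that a set $S\subset\mathbb Z^d$ **splits** a cube if it meets at least two of its cells. The following observation plays the role of the covering lemma of Aizenman and Duminil-Copin (2021).

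**Lemma 4.1.** *A finite set $S$ splits at most $2|S|$ cubes, counting all side lengths $R\ge4$.*

*Proof.* Let $N_R$ be the number of cubes of side $R$ that meet $S$. Then $S$ splits at most $N_{R/4}-N_R$ cubes of side $R$. The sum over $R=4,8,\dots$ is at most $N_1+N_2\le2|S|$. ∎

The main step is the next lemma.

**Lemma 4.2.** *For each $\delta\in(0,1)$ there is a power of two $M\le C\delta^{-21}$ with the following property. Suppose that $s$ is a power of $2$ with $I(s)\ge\delta$, and let $Q$ be a good cube of side $R:=Ms$. Then*
$$\sum_{\substack{\omega,\omega'\in\mathcal W_L\\ \omega\cap\omega'\text{ splits }Q}}z(\omega)z(\omega')\ \ge\ c\,\delta^{20}M^{-12d}L^{2d}R^d. \tag{4.1}$$

*Proof.* Let $M$ be the least power of $2$ exceeding $C_2\delta^{-21}$, where $C_2$ is a large constant. In particular, $M\ge16D$.

Let $P$ be a cell of $Q$ satisfying (3.2), and let $P_1,P_2$ be two other cells. Choose central sites $a\in P_1$ and $b\in P_2$, each at distance at least $R/8$ from the complement of its cell. Then $a+B_{Ds}\subset P_1$ and $b+B_{Ds}\subset P_2$.

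Consider quadruples $X=(\omega_1,\omega_2,\eta_a,\eta_b)$, where

- $\omega_1$ goes from $B_L$ to $P$, and $\omega_2$ goes from $P$ to $B_L$;
- $\eta_a\in a+\mathcal W_s$ and $\eta_b\in b+\mathcal W_s$.

Give $X$ the mass $\mu(X):=z(\omega_1,\omega_2)z(\eta_a)z(\eta_b)$. The total mass is at most $CA$, where
$$A:=L^dR^{2d}s^{3d}.$$

Call two quadruples $X,X'$ **linked** if $\eta_a\cap\eta_a'$ meets $P_1$ and $\eta_b\cap\eta_b'$ meets $P_2$. By (2.7) at scale $s$, the pairs in $\mathcal W_s$ that share a site in $B_{Ds}$ have weight at least $\delta s^{3d}/2$. Together with (3.2), this gives
$$(\mu\times\mu)(\text{linked})\ge(c_1\delta^4L^dR^{2d})^2(\delta s^{3d}/2)^2=c\,\delta^{10}A^2. \tag{4.2}$$

Call $X$ **clean** if the three sets $\omega_1\cup\omega_2$, $\eta_a$ and $\eta_b$ are pairwise disjoint. We claim that
$$\mu(\text{not clean})\le CA\,M^{-\alpha}\log M. \tag{4.3}$$
By (2.4), (2.5) and Lemma 2.1(3), the pairs $(\omega_1,\omega_2)$ that visit a given site $w$ have weight at most
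$$CL^dR^d\sum_{v\in P}g(v-w)\le CL^dR^{2d}(R+|w-a|)^{-\alpha}.$$
By (2.6), the walks $\eta_a$ that visit $w$ have weight at most $Cs^{3d/2}\cdot s^\alpha(s+|w-a|)^{-d}$. So the quadruples in which $\eta_a$ meets $\omega_1\cup\omega_2$ have mass at most
$$CA\sum_w s^\alpha(s+|w|)^{-d}(R+|w|)^{-\alpha}\le CA\,M^{-\alpha}\log M. \tag{4.4}$$
The same bound holds for $\eta_b$.

The quadruples in which $\eta_a$ meets $\eta_b$ have mass at most
$$CA\sum_w s^\alpha(s+|w-a|)^{-d}\cdot s^\alpha(s+|w-b|)^{-d}.$$
If $|w-b|\ge|w-a|$, then $|w-b|\ge c(R+|w-a|)$, so $s^\alpha(s+|w-b|)^{-d}\le C(R+|w-a|)^{-\alpha}$. The other case is symmetric. Thus (4.4) applies again, and (4.3) follows.

Since $\alpha\ge1/2$, we have $M^{-\alpha}\log M\le CM^{-10/21}$. If $C_2$ is large enough, then (4.2) and (4.3) give
$$(\mu\times\mu)(\text{linked, both clean})\ge c\,\delta^{10}A^2. \tag{4.5}$$

Next, we join the pieces. Put
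$$\omega(X):=\omega_1\circ\eta_a\circ\eta_b\circ\omega_2\in\mathcal W_L .$$
Call a step **long** if both of its endpoints lie in $Q$ and its length is at least $R/16$. The three joining steps of $\omega(X)$ are long, and each has $K\ge cR^{-3d/2}$. If $X$ is clean, then parts (2) and (4) of Lemma 2.1 give
$$z(\omega(X))\ge cR^{-9d/2}\mu(X). \tag{4.6}$$
If $X$ and $X'$ are linked, then $\omega(X)\cap\omega(X')$ splits $Q$.

A walk may equal $\omega(X)$ for many $X$. As in Lyons, Peres and Schramm (2003), we avoid having to select one of them by applying the second moment method to a weighted count. Let $Y(\omega)$ be the number of long steps of $\omega$. The quadruple $X$ is determined by $\omega(X)$ and the positions of the joining steps, so at most $Y(\omega)^3$ quadruples give the same walk $\omega$. Therefore (4.5) and (4.6) imply
$$\sum_{\omega\cap\omega'\text{ splits }Q}z(\omega)z(\omega')\,Y(\omega)^3Y(\omega')^3\ \ge\ c\,\delta^{10}R^{-9d}A^2=c\,\delta^{10}M^{-6d}L^{2d}R^d. \tag{4.7}$$

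To bound the moments of $Y$, cut a walk at $k\ge1$ of its long steps and use parts (2) and (3) of Lemma 2.1. The first and last pieces each contribute at most $CL^\alpha$. The sum of $K$ over all long steps is at most $CR^{d-\alpha}=CR^\alpha$. Each later long step, together with the piece leading to it, contributes at most
$$\max_v\sum_{u\in Q}G(v-u)\sum_{|v'-u|\ge R/16}K_{uv'}\le CR^\alpha R^{-\alpha}=C.$$
Hence $\sum_{\omega\in\mathcal W_L}z(\omega)\binom{Y(\omega)}k\le C^{k+1}L^dR^\alpha$, and so
$$\sum_{\omega,\omega'\in\mathcal W_L}z(\omega)z(\omega')\,Y(\omega)^6Y(\omega')^6\le CL^{2d}R^d. \tag{4.8}$$
The Cauchy–Schwarz inequality, applied to (4.7) and (4.8), proves (4.1). ∎

**Corollary 4.3.** *Let $p:=21+252d$. For all $\delta\in(0,1)$,*
$$\#\{k\ge0:I(2^k)\ge\delta\}\le C\delta^{-p}.$$

*Proof.* Let $L$ be any power of $2$ with $I(L)\ge\delta$. Let $m$ be the number of powers of two $s\le L/M$ with $I(s)\ge\delta$. For each such $s$, Lemma 3.2 supplies at least $c\,\delta(L/Ms)^d$ good cubes of side $Ms$. Different values of $s$ give different cubes.

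Sum (4.1) over all these cubes. By Lemma 4.1 and (2.6),
$$c\,m\,\delta^{21}M^{-12d}L^{3d}\le2\sum_{\omega,\omega'\in\mathcal W_L}z(\omega)z(\omega')\,|\omega\cap\omega'|\le CL^{3d}.$$
Thus $m\le C\delta^{-p}$. Only $\log_2M$ powers of $2$ lie in $(L/M,L]$. The resulting bound does not depend on $L$, which proves the corollary. ∎

*Proof of Lemma 1.2.* For $\beta<\beta_c$, combine Corollary 4.3 with Lemma 2.2. If $\Delta_n(2^k)>\delta$ at $\beta_c$ for all $k$ in a finite set, then by left-continuity the same inequalities hold for some $\beta<\beta_c$. So the bound holds at $\beta_c$ too. ∎

*Proof of Theorem 1.1.* By Lemma 1.2, $\Delta_n(2^k)\to0$. Since (2.8) is nonnegative, $L^{3dn/2}\Delta_n(L)$ is nondecreasing in $L$. Hence $\Delta_n(L)\to0$, and Lemma 2.2 gives $\Gamma_n(\Phi_L(f))\to0$.

The variances of $\Phi_L(f)$ are bounded by (2.2). The moments $\langle\Phi_L(f)^m\overline{\Phi_L(f)}{}^{\,n}\rangle$ with $m\ne n$ vanish by rotation invariance. By the method of moments, every subsequential limit of $\Phi_L(f)$ is a centered complex Gaussian variable. Since $\Phi_L$ is complex linear in $f$, the joint limits are Gaussian as well. ∎

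## 5. The One-Dimensional Model

When $d=1$, intersections at one scale force intersections at every smaller scale. The reason is that $\alpha<1$, so walks tend to enter an interval by a jump comparable to its length.

**Lemma 5.1.** *Let $d=1$, $\beta<\beta_c$ and $\delta\in(0,1)$. If $I(L)\ge\delta$, then $I(s)\ge c\,\delta^2$ for every power of two $s\in[4,L]$.*

*Proof.* By (2.7), the pairs in $\mathcal W_L$ that meet in $B_{DL}$ have weight at least $\delta L^3/2$. Cover $B_{DL}$ by at most $CDL/s$ intervals of the form $o+B_{s/2}$, and fix one of them.

Let $r,r'\in[s/2,s)$ be integers. If $\omega\in\mathcal W_L$ visits $o+B_{s/2}$, let $\eta$ be the part of $\omega$ from its first visit to $o+B_r$ until its last visit to $o+B_{r'}$. Then $\eta\in o+\mathcal W_s$, and $\eta$ contains every visit of $\omega$ to $o+B_{s/2}$.

The part of $\omega$ before $\eta$ is either empty or ends with a step into $o+B_r$ from outside. The part after $\eta$ is similar. By parts (2) and (3) of Lemma 2.1 and by (2.5), the walks $\omega$ that produce a given $\eta:x\to y$ have total weight at most $z(\eta)e_r(x)e_{r'}(y)$, where
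$$e_r(x):=C\,\mathbf 1_{\{|x-o|\le r\}}\Big(1+L^{1/2}\big(r+1-|x-o|\big)^{-1/2}\Big).$$
For every $x$, the average of $e_r(x)$ over $r\in[s/2,s)$ is at most $C(L/s)^{1/2}$.

Apply this to both walks of a pair, and average independently over all four radii. The pairs that meet in $o+B_{s/2}$ then have weight at most $C(L/s)^2s^3I(s)$. Summing over the intervals gives $\delta L^3\le CDL^3I(s)$. Since $D=C_1/\delta$, the lemma follows. ∎

*Proof of Theorem 1.3.* Let $\beta<\beta_c$. If $I(L)\ge\delta$, then Lemma 5.1 and Corollary 4.3 give $\log L\le C\delta^{-2p}$. Since $I$ is bounded, it follows that
$$I(L)\le C(\log L)^{-1/(2p)}\qquad(L\ge2).$$
The first assertion now follows from Lemma 2.2, and it extends to $\beta_c$ by left-continuity.

For the second assertion, put $\chi_r:=\sum_{x\in B_r}G(x)$. Cut each walk from $0$ that leaves $B_r$ at its first step out of $B_r$. Parts (2) and (3) of Lemma 2.1 give
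$$\chi\le\chi_r+\chi\sum_{u\in B_r}G(u)\sum_{v\notin B_r}K_{uv}.$$
The inner sum is at most $C(r+1-|u|)^{-1/2}$. Averaging over integers $r\in[m,2m)$ yields
$$\chi\le\chi_{2m}\big(1+C\chi m^{-1/2}\big).$$
Thus $\chi_{2m}\ge c\min(\chi,m^{1/2})$. Since $V_{4m}\ge|B_{2m}|\,\chi_{2m}$, we obtain $V_L\ge cL^{3/2}$ for $1\le L\le\chi^2$. At $\beta_c$ this holds for all $L\ge1$, because $V_L$ increases with $\beta$ and $\chi\to\infty$ as $\beta\uparrow\beta_c$. The upper bound follows from (2.2). ∎

## 6. Concluding Remarks

It remains to treat general normalizations.

*Proof of Corollary 1.4.* Write $L=L_j$ and $V_L=\varepsilon L^{3d/2}$, so that $\varepsilon\le C$. By passing to subsequences, we may assume that $\varepsilon$ converges. If its limit is positive, Theorem 1.1 applies. So suppose that $\varepsilon\to0$.

Let $f$ be supported in $[-\lambda,\lambda]^d$, where $\lambda$ is a positive integer. Constants may now depend on $n$ and $f$. Put
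$$h(w):=\sum_{x\in B_{\lambda L}}G(x-w),\qquad h^+(w):=\sum_{x\in B_{\lambda L}}G^+(x-w).$$
Since $G$ is nonnegative and positive definite, covering by translates of $B_L$ gives $V_{(\lambda+1)L}\le CV_L$. For the same reason,
$$|B_L|\,h(w)\le\sum_{x\in B_{(\lambda+1)L}}\ \sum_{y\in w+B_L}G(x-y)\le CV_L .$$
Thus $h\le C\varepsilon L^\alpha$. Since $V_L\ge|B_L|$, the same bound holds for $h^+$. With $b(w):=(1+|w|/L)^{-\alpha}$, inequality (2.5) then gives
$$h(w),\ h^+(w)\le CL^\alpha\min\big(\varepsilon,b(w)\big).$$

By Lemma 2.2, (2.9) and (2.4), the absolute value of the quantity in the corollary is at most
$$CV_L^{-2}\sum_wh(w)^2h^+(w)^2. \tag{6.1}$$
Indeed, the corresponding bound on the sum of (2.8) holds for $\beta<\beta_c$, and it passes to $\beta_c$ by monotone convergence.

Fix an integer $R\ge1$, and let $\zeta:=L^{2d}G(RLe_1)/V_L$. The sites in $B_{(R+\lambda)L}$ contribute at most $CR^d\varepsilon^2$ to (6.1). For all other sites, (2.1) gives $h(w)\le C\zeta\varepsilon L^\alpha$, whence $h(w)^2\le C\zeta\varepsilon L^db(w)$. Summing over dyadic annuli shows that
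$$\sum_wb(w)\min\big(\varepsilon,b(w)\big)^2\le C\varepsilon L^d.$$
So these sites contribute at most $C\zeta$ to (6.1). Let $j\to\infty$ and then $R\to\infty$, and use (1.1). ∎

**Remark 6.1.** Reflection positivity enters Lemma 1.2 and Theorems 1.1 and 1.3 only through (2.2) and the finiteness of $\beta_c$. These results therefore hold for any symmetric, translation-invariant couplings $J_{xy}\asymp|x-y|^{-3d/2}$ for which those two facts are known.

For $d=2,3$, Lemma 1.2 shows that only boundedly many scales are appreciably non-Gaussian, uniformly in $\beta$. It does not prevent those scales from tending to infinity as $\beta\uparrow\beta_c$. Lemma 5.1 rules this out for $d=1$, but its proof needs $\alpha<1$.

**Question 6.2.** For $d=2,3$, does $\Delta_n(L)\to0$ uniformly in $\beta\le\beta_c$? Is $V_L\asymp L^{3d/2}$ at $\beta_c$?

Renormalization group calculations predict that $\Delta_2(L)$ has order $1/\log L$ at $\beta_c$, which is much smaller than our bound. They also predict Gaussian limits for spins with any number of components. Our proof uses two components in both Lemma 2.1 and Lemma 3.1.

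**Question 6.3.** Does Theorem 1.1 hold for the $O(N)$ model with $N\ge3$?
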